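\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Problem}[Thm]{Problem}
\newtheorem{Rmk}[Thm]{Remark}
\newcommand{\mX}{\mathcal X}
\newcommand{\mY}{\mathcal Y}
\newcommand{\mW}{\mathcal W}
\newcommand{\mT}{\mathcal T}
\newcommand{\mU}{\mathcal U}
\newcommand{\mS}{\mathcal S}
\newcommand{\inv}{^{-1}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\gd}{\operatorname{gd}}
\newcommand{\lfp}{\operatorname{lfp}}
\newcommand{\muGF}{\mu\mathsf{GF}}
\newcommand{\GSO}{\mathsf{GSO}}
\newcommand{\GNR}{\mathsf{GNR}}

\begin{document}

\title[Finite approximation of free amalgams]{Finite approximation of free amalgams:\\ recursive constraints and the finite satisfiability problem}
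\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let the vertices of a finite graph carry finite relational structures, and let its edges carry partial isomorphisms. Every cover of the graph gives rise to an amalgam of these structures. We determine when the amalgam over some finite cover omits a prescribed, in general infinite, family of homomorphic images. The criterion applies to every family that is definable both in Datalog and in guarded second-order logic, and it is effective. It asks that no information be lost along the cycles of a certain finite graph of types.

As an application, finite satisfiability is shown to be decidable for a logic with guarded negation and nested, parametrised recursion. This solves the finite satisfiability problem for propositional dynamic logic with intersection and converse, and the finite entailment problem for conjunctive two-way regular path queries over guarded theories. We also obtain a Herwig--Lascar theorem for recursive constraints. Finally, a finitely axiomatised Horn Fra\"iss\'e class is shown to have the extension property for partial automorphisms if and only if its limit does not have the strict order property.
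\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

In~\cite{HL}, Herwig and Lascar studied structures that admit no homomorphism from any member of a given finite family of finite structures. They proved that if some partial automorphisms of a finite structure extend to automorphisms of such a structure, then they extend to automorphisms of a finite one. Their theorem is equivalent to those of Ash~\cite{Ash} and Ribes--Zalesskii~\cite{RZ}, see~\cite{ABO2}. All three compare a free, tree-like construction with its finite quotients: finitely many obstructions that are absent from the former can be kept out of one of the latter. In finite model theory the same principle says that a guarded sentence with a model avoiding a conjunctive query has a finite such model~\cite{BGO,O1}.

The principle breaks down for obstructions that are described recursively. The infinite directed line contains no directed cycle, while each of its finite quotients does. Odd cycles, on the other hand, can be avoided. The question is then which recursive constraints survive finite approximation, and whether this can be decided.

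Its best known instance concerns propositional dynamic logic (PDL) with intersection of programs. Danecki~\cite{Dan} proved in 1984 that satisfiability for this logic is decidable. The result has since been extended to converse programs~\cite{GLL}, to unary negation with regular path expressions~\cite{JLMS}, and to guarded negation with fixed points that have unguarded parameters~\cite{BBV}. All these proofs rest on infinite tree-like models. The logics can forbid cycles, so they lack the finite model property, and to our knowledge the following has remained open.

\begin{Problem}\label{problem}
Is it decidable whether a formula of PDL with intersection, or of PDL with intersection and converse, has a finite model?
\end{Problem}

The closest positive results restrict the interaction of recursion and cycles. Finite satisfiability is decidable for guarded and guarded negation fixed point logic~\cite{BB,BCS}, where a recursion cannot remember its starting point, and for unary negation with transitive relations~\cite{DK}. Finite entailment of conjunctive regular path queries is decidable over the description logic $\mathcal{ALC}$, when neither theory nor query may use converses~\cite{GGIM}. For partial automorphisms, the general theorem of Hubi\v cka, Kone\v cn\'y and Ne\v set\v ril~\cite{HKN} admits infinitely many obstructions under a local finiteness hypothesis, which leaves only boundedly many of them relevant in each instance.

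We give an exact criterion for finite approximability (Lemma~\ref{lem:main}). It covers every constraint that can be expressed both in Datalog and in guarded second-order logic, and it has the following consequences.
\begin{enumerate}
\item It is decidable whether a sentence of guarded fixed point logic has a finite model that avoids such a constraint (Theorem~\ref{thm:finsat}). Hence finite satisfiability is decidable for guarded negation logic with nested, possibly non-linear recursion with parameters (Theorem~\ref{thm:GNR}). In particular, Problem~\ref{problem} has an affirmative answer.
\item Under such a constraint, partial automorphisms extend to a finite structure if and only if they extend to an arbitrary structure on which each element of the resulting group has finite orbits. Whether they do is decidable (Theorem~\ref{thm:HL}).
\item For finitely axiomatised Horn Fra\"iss\'e classes, the strict order property is the only obstacle to extending partial automorphisms (Theorem~\ref{thm:horn}).
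\end{enumerate}

Our starting point is the solution of the $F$-inverse cover problem by Auinger, Bitterlich and Otto~\cite{ABO1}. Their groups allow a path to be replaced by one that uses fewer edges and has the same value \textsl{in the same finite group}. Classical approximation theorems retain the value only in a quotient fixed beforehand. The difference is essential here, because a recursion requires an unbounded number of replacements. We use the version for several paths at once, which rests on Otto's $N$-acyclic groupoids~\cite{O2}; compare~\cite{ABO2}. The new ingredient is a boundedness result: under our criterion, whatever can be derived about a tuple in the free amalgam is witnessed by a bounded number of paths, of which only the endpoints and the sets of edges matter.

Two further ideas have been borrowed. Our types are Myhill--Nerode classes, as used for forbidden homomorphisms in~\cite{HN,BKR}. That transitions on a cycle of a finite automaton can be reversed, as far as finite groups can tell, goes back to the work around Ash's theorem; see~\cite{PZ}.

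Section~\ref{sec:models} states the main lemma and derives the applications from it. Section~\ref{sec:tools} provides tools concerning types and covers. Two lemmas on paths, one of them the boundedness result, are proved in Section~\ref{sec:two}. They are combined in Section~\ref{sec:construction} to prove the main lemma.

\section{Queries and finite models}\label{sec:models}

\subsection{Preliminaries}
Signatures are finite and relational, with symbols of positive arity, and structures are non-empty. A \emph{fact} of a structure is a relational atom $R(\bar a)$ that holds in it. A set or tuple of elements is \emph{guarded} if its members all coincide or all occur in one fact. We write $\gd(\bar x)$ for the existential positive formula which says that $\bar x$ is guarded.

\emph{Guarded fixed point logic} $\muGF$ allows the Boolean connectives and the quantifications $\exists\bar y(\alpha\wedge\varphi)$ and $\forall\bar y(\alpha\to\varphi)$, where $\alpha$ is an atom of the signature, or an equality, containing all free variables of $\varphi$. It also allows least and greatest fixed points without parameters. As usual, simultaneous fixed points can be rewritten as nested ones. A \emph{guarded bisimulation} between $C$ and $A$ is a non-empty set $\mathcal I$ of finite partial isomorphisms with the following property: for every $f\in\mathcal I$ and every guarded set $S$ of $C$, some $f'\in\mathcal I$ is defined on $S$ and agrees with $f$ where both are defined; and likewise for the inverses and the guarded sets of $A$.

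\begin{Thm}[Gr\"adel--Walukiewicz~\cite{GW}; B\'ar\'any--Boja\'nczyk~\cite{BB}]\label{thm:BB}
Sentences of $\muGF$ are invariant under guarded bisimulation. It is decidable whether a sentence of $\muGF$ has a finite model.
\end{Thm}

\emph{Guarded second-order logic} $\GSO$ extends first-order logic by quantifiers over sets of guarded tuples~\cite{GHO}. It contains monadic second-order logic, and amounts to monadic second-order logic with quantification over sets of facts.

\subsection{Queries and types}
A \emph{pp-formula} is built from relational atoms, equalities and $\top$ by means of $\wedge$ and $\exists$. Elements of structures may serve as variables, and substitutions are understood to avoid capture.

A \emph{query} is a class $Q$ of finite structures such that $B\in Q$ whenever $B$ is finite and some member of $Q$ has a homomorphism to $B$. A structure is \emph{$Q$-free} if none of its finite substructures lies in $Q$. A pp-formula \emph{forces} $Q$ if every finite structure in which it is satisfiable lies in $Q$. For pp-formulas $\alpha$ and $\beta$ we write
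\[
\alpha\vdash\beta\quad\text{if, for all pp-formulas $\gamma$,}\quad
\beta\wedge\gamma\text{ forces }Q\ \Longrightarrow\ \alpha\wedge\gamma\text{ forces }Q .
\]
Thus $\alpha$ is at least as strong as $\beta$ for the purpose of producing $Q$. Logical consequence is denoted by $\models$.

\begin{Lemma}\label{lem:rules}
The relation $\vdash$ is a preorder containing $\models$. If $\alpha\vdash\beta$, then $\alpha\wedge\delta\vdash\beta\wedge\delta$ and $\exists x\,\alpha\vdash\exists x\,\beta$, and $\alpha\vdash\beta$ is preserved by every substitution of variables for free variables.
\end{Lemma}

\begin{proof}
The assertions up to conjunction are immediate. The formula $(\exists x\,\alpha)\wedge\gamma$ is satisfiable in the same structures as $\alpha\wedge\exists x\,\gamma$, and likewise for $\beta$; this settles quantification. Injective renamings clearly preserve $\vdash$. Any substitution is obtained by renaming the free variables to fresh ones, conjoining equalities, and quantifying the fresh variables.
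\end{proof}

These rules will be used without reference. Write $\alpha\approx\beta$ if $\alpha\vdash\beta$ and $\beta\vdash\alpha$. A \emph{type over} a finite set $V$ is an $\approx$-class of pp-formulas with free variables in $V$; we denote types by their representatives. For a set $\Gamma$ of pp-formulas, $\Gamma\vdash\beta$ means that $\alpha\vdash\beta$ for some finite conjunction $\alpha$ of members of $\Gamma$.

\begin{Def}[regular query]\label{def:regular}
A query $Q$ is \emph{regular of width $k$}, where $k\ge1$, if
\begin{enumerate}
\item every member of $Q$ satisfies a pp-sentence which forces $Q$ and is written with $k$ (reusable) variables;
\item there are only finitely many types over each finite set.
\end{enumerate}
It is \emph{definable} if it is defined, on finite structures, both by a Datalog program and by a sentence of $\GSO$.
\end{Def}

As input to an algorithm, a definable query is given by a program and a sentence that are promised to be equivalent. The next statement is proved in Section~\ref{subsec:types}.

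\begin{Prop}\label{prop:effective}
A definable query is regular, and a width can be computed. For every finite set $V$ one can compute representatives of all types over $V$, and the relation $\vdash$ is decidable.
\end{Prop}

\subsection{Patterns and their amalgams}
Graphs are taken in the sense of Serre: each edge $e\colon u\to v$ has an inverse $e\inv\colon v\to u$, distinct from $e$. Paths may repeat vertices and edges, and may be empty. A \emph{cover} of a connected graph $\mX$ is a connected graph together with a morphism to $\mX$ that is bijective on the edges leaving each vertex.

\begin{Def}[pattern, amalgam]
A \emph{pattern} is a finite connected graph $\mX$ with a finite structure $A_v$ for every vertex $v$, and a partial isomorphism $\rho_e$ from $A_u$ to $A_v$ for every edge $e\colon u\to v$, such that $\rho_{e\inv}=\rho_e\inv$. The vertices and edges of a cover $\mY$ of $\mX$ inherit these data. The \emph{amalgam} $C(\mY)$ is the disjoint union of the structures $\{y\}\times A_y$, for the vertices $y$ of $\mY$, factored by the equivalence generated by
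\[
(y,a)\sim(y',\rho_e(a))\qquad(e\colon y\to y'\text{ in }\mY,\ a\in\dom\rho_e).
\]
Its facts are the images of the facts of the $A_y$. The class of $(y,a)$ is denoted by $[y,a]$, and the elements $[y,a]$ with $a\in A_y$ form the \emph{piece} at $y$.
\end{Def}

A morphism of covers $\mY'\to\mY$ induces a surjective homomorphism $C(\mY')\to C(\mY)$. So if $C(\mY)$ is $Q$-free, then so is $C(\mY')$. We write $\mT$ for the universal cover of $\mX$ and $F$ for its free group of deck transformations. The group $F$ acts on the \emph{free amalgam} $C(\mT)$. As $\mT$ is a tree, each map $a\mapsto[t,a]$ is injective, and the vertices whose pieces contain a given element form a subtree.

Let $Q$ be regular of width $k$, and fix a set $Z$ of $k$ new variables. Let $e\colon u\to v$ be an edge, and let $d$ be a pp-formula with free variables in $A_u\cup Z$. We write $d|_e$ for the result of existentially quantifying the variables in $A_u\setminus\dom\rho_e$. We write $e_*d$ for the result of renaming each $a\in\dom\rho_e$ to $\rho_e(a)$ in $d|_e$.

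\begin{Def}[typing]
A \emph{typing} assigns to each vertex $v$ of $\mX$ a type $\tau_v$ over $A_v$ such that
\begin{enumerate}
\item[(T1)] $\tau_v\vdash R(\bar a)$ for every fact $R(\bar a)$ of $A_v$;
\item[(T2)] $\tau_v\vdash e_*\tau_u$ for every edge $e\colon u\to v$;
\item[(T3)] $\tau_v$ does not force $Q$.
\end{enumerate}
\end{Def}

Given a typing, a \emph{state at $v$} is a type $d$ over $A_v\cup Z$ with $d\vdash\tau_v$. It records how $k$ elements, possibly far away, are related to a piece. States are carried along an edge $e\colon u\to v$ by
\[
d\cdot e:=\tau_v\wedge e_*d ,
\]
and along a path $p$ by iteration; the result is written $d\cdot p$. The free variables of $e_*d$ lie in $\dom\rho_{e\inv}\cup Z$, so $(e\inv)_*(d\cdot e)$ is logically equivalent to $(e\inv)_*\tau_v\wedge d|_e$. By (T2),
\begin{equation}\label{eq:backforth}
d\cdot e\cdot e\inv\approx\tau_u\wedge d|_e .
\end{equation}

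\begin{Def}[reversibility]
The step $(d,e)$ is \emph{reversible} if $d\cdot e\cdot e\inv\approx d$, that is, if $\tau_u\wedge d|_e\vdash d$. The typing is \emph{reversible} if $(d,e)$ is reversible whenever $e$ is the first edge of a closed path $p$ in $\mX$ with $d\cdot p\approx d$.
\end{Def}

\subsection{The main result}

\begin{Lemma}[main lemma]\label{lem:main}
For a regular query $Q$ and a pattern $\mX$, the following are equivalent:
\begin{enumerate}
\item $C(\mY)$ is $Q$-free for some finite cover $\mY$ of $\mX$;
\item there is an $F$-equivariant homomorphism from $C(\mT)$ to a $Q$-free structure $B$ on which $F$ acts by automorphisms in such a way that every element of $F$ has only finite orbits;
\item $\mX$ has a reversible typing.
\end{enumerate}
\end{Lemma}

\begin{Rmk}
Let $Q$ consist of the digraphs with a directed cycle. Let $\mX$ have one vertex, carrying the single fact $E(a,b)$, and one loop $e$ with $\rho_e\colon b\mapsto a$. The free amalgam is the directed line, and $\tau=E(a,b)$ is a typing. The state $d=E(z,a)\wedge E(a,b)$ satisfies $d\cdot e\approx d$. However, $d|_e\approx E(z,b)$, and this does not tell us that $z$ precedes $a$. So the typing is not reversible.
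\end{Rmk}

The main lemma will be proved in Section~\ref{sec:construction}. We first draw its consequences.

\subsection{Finite satisfiability}

\begin{Thm}\label{thm:finsat}
Given a sentence $\psi$ of $\muGF$ and a definable query $Q$, it is decidable whether $\psi$ has a finite model outside $Q$.
\end{Thm}

\begin{proof}
To a finite structure $A$ we attach a pattern $\mX(A)$. Its vertices are the non-empty guarded tuples $\bar a$ without repetitions, and $A_{\bar a}$ is the substructure induced on $\bar a$. For each ordered pair $(\bar a,\bar b)$ of vertices and each set $I$ of common entries there is an edge $\bar a\to\bar b$, with a formal inverse, that carries the identity on $I$. The graph is connected because $I$ may be empty.

For every cover $\mY$, the map $[y,a]\mapsto a$ is a homomorphism $C(\mY)\to A$ whose restrictions to the pieces are partial isomorphisms. These restrictions form a guarded bisimulation. Indeed, each guarded set of $C(\mY)$ lies in a piece. Conversely, given $y$ over $\bar a$ and a vertex $\bar b$, lift at $y$ the edge $\bar a\to\bar b$ that carries all common entries.

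If $A\notin Q$, then $C(\mX(A))\notin Q$, so $\mX(A)$ has a reversible typing by Lemma~\ref{lem:main}. If $A$ satisfies $\psi$ and $\mX(A)$ has a reversible typing, then the lemma gives a finite $C(\mY)\notin Q$, which satisfies $\psi$ by Theorem~\ref{thm:BB}. Thus $\psi$ has a finite model outside $Q$ if and only if it has a finite model $A$ for which $\mX(A)$ has a reversible typing. We express the latter in $\muGF$ over a larger signature.

For each $j\ge1$ up to the maximal arity, and each type $\tau$ over $\{x_1,\dots,x_j\}$ that does not force $Q$, take a new $j$-ary symbol $P_\tau$. Guarded first-order sentences can state the following: the $P_\tau$ hold only of vertices of $\mX(A)$; every vertex satisfies exactly one of them; and (T1) holds.

In terms of positions, an edge $\bar a\to\bar b$ is a partial injection $\rho$ with $b_{\rho(i)}=a_i$ for $i\in\dom\rho$, and every such $\rho$ occurs. For a formula $\chi(\bar y)$ let $\langle\rho,\tau'\rangle\chi$ be obtained from $P_{\tau'}(\bar y)\wedge\chi(\bar y)$ by substituting $x_i$ for $y_{\rho(i)}$ and existentially quantifying the remaining $y$'s. This quantification is guarded. Condition (T2) is expressed by
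\[
\forall\bar x\,\big(P_\tau(\bar x)\to\neg\langle\rho,\tau'\rangle\top\big)\qquad\text{for all }\tau,\rho,\tau'\text{ with }\tau'\not\vdash\rho_*\tau .
\]

Let $q=(\tau,d)$ range over the pairs in which $d\vdash\tau$ is a type over the variables of $\tau$ together with $Z$. A \emph{move from $q$} is a pair $m=(\rho,\tau')$. It leads to $qm=(\tau',\tau'\wedge\rho_*d)$, and it is reversible if $\tau\wedge d|_\rho\vdash d$. Consider the system
\[
X_q(\bar x)\leftrightarrow Y_q(\bar x),\qquad
Y_q(\bar x)\leftrightarrow\bigvee_{m\text{ irreversible}}\langle m\rangle X_{qm}\ \vee\bigvee_{m\text{ reversible}}\langle m\rangle Y_{qm},
\]
with an outer greatest fixed point for the $X_q$ and an inner least fixed point for the $Y_q$. At a vertex $\bar a$ of type $\tau$, the formula $X_{(\tau,d)}(\bar a)$ says that $d$ can be carried along an infinite path with infinitely many irreversible steps. If $A$ is finite, there are finitely many pairs of a vertex and a state. Such a path then exists from some pair if and only if an irreversible step lies on a cycle of pairs. Hence the sentences $\forall\bar x(P_\tau(\bar x)\to\neg X_{(\tau,d)}(\bar x))$ express reversibility.

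All these sentences are computable by Proposition~\ref{prop:effective}. It remains to apply Theorem~\ref{thm:BB} to their conjunction with $\psi$.
\end{proof}

We turn to logics in which recursion and negation are nested. Let $\GNR$, \emph{guarded negation with recursion}, be given by the grammar
\begin{align*}
\varphi::={}&R(\bar x)\mid x=y\mid X(\bar x)\mid\varphi\wedge\varphi\mid\varphi\vee\varphi\mid\exists x\,\varphi\\
&\mid\alpha\wedge\neg\varphi\mid[\lfp_{X,\bar x}\ \gd(\bar x)\wedge\varphi](\bar y).
\end{align*}
In $\alpha\wedge\neg\varphi$, the formula $\varphi$ has no free relation variables, and $\alpha$ is an atom of the signature, or an equality, containing all free variables of $\varphi$. The body of a fixed point may have free variables other than $\bar x$. These \emph{parameters} need not be guarded. This is the logic of~\cite{BBV} without recursion through negation. It contains all reflexive transitive closures
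\begin{equation}\label{eq:tc}
[\lfp_{X,y}\ y=u\vee\exists x\,(X(x)\wedge\varphi(x,y,\bar z))](v),
\end{equation}
since single elements are guarded.

\begin{Thm}\label{thm:GNR}
Given sentences $\varphi$ of $\GNR$ and $\psi$ of $\muGF$, it is decidable whether $\varphi\wedge\psi$ has a finite model.
\end{Thm}

\begin{proof}
For each subformula $\nu=\alpha(\bar x)\wedge\neg\chi$ of $\varphi$ take a new symbol $N_\nu$. For any subformula $\chi$, let $\chi^\circ$ result from replacing its maximal subformulas of the form $\nu$ by $N_\nu(\bar x)$. Consider $\varphi^\circ$ together with the following sentences, for all $\nu$:
\[
\forall\bar x\,(N_\nu(\bar x)\to\alpha),\qquad
\forall\bar x\,(\alpha\to N_\nu(\bar x)\vee\chi^\circ),\qquad
\neg\exists\bar x\,(N_\nu(\bar x)\wedge\chi^\circ).
\]
By induction on the nesting of negations, the displayed sentences say that each $N_\nu$ is the relation defined by $\nu$. So we may replace $\varphi$ by this list.

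The formulas $\varphi^\circ$ and $\chi^\circ$ in the list are existential positive least fixed point formulas. They translate into Datalog, with parameters turned into additional arguments. They also translate into $\GSO$, since for fixed values of the parameters each fixed point is the least closed set of guarded tuples. Hence the sentences of the third kind together say that a definable query $Q$ fails.

In the other sentences, $\varphi^\circ$ and the $\chi^\circ$ occur positively. Write their programs with heads of positive arity and distinct head variables. To the body of each rule add an atom $W(\bar w)$, where $W$ is a new symbol and $\bar w$ lists all variables of the rule. The modified programs are simultaneous least fixed points in $\muGF$. They always compute subsets of the original relations, and compute these relations exactly when each $W$ holds of all tuples. The modification therefore does not affect finite satisfiability, and Theorem~\ref{thm:finsat} applies.
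\end{proof}

\begin{Cor}\label{cor:PDL}
Finite satisfiability is decidable for PDL with intersection and converse, and for the unary negation fragment with regular path expressions. It is also decidable whether all finite models of a sentence of $\muGF$ satisfy a given union of conjunctive two-way regular path queries.
\end{Cor}

\begin{proof}
Translate programs and path expressions into formulas with two free variables. Converse, union, intersection, composition and tests are existential positive operations, and iteration is given by~\eqref{eq:tc}. Negation is applied only to formulas with at most one free variable $x$, and is guarded by $x=x$. All three problems thus reduce to Theorem~\ref{thm:GNR}.
\end{proof}

\subsection{Extending partial automorphisms}
Let $P$ be a set of partial automorphisms of a finite structure $A$. A \emph{solution} for $(A,P)$ is a structure $B$ containing $A$ as an induced substructure, with an automorphism $\hat p$ extending each $p\in P$. It is \emph{periodic} if every element of the group generated by the $\hat p$ has only finite orbits.

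Let $\mX(A,P)$ be the pattern with one vertex, carrying $A$, and one loop for each $p\in P$, carrying $p$. Here $F$ is free on $P$, the tree $\mT$ is its Cayley graph, and $[g,a]=[gp,p(a)]$ for $a\in\dom p$. For every normal subgroup $K$ of $F$, the group $F$ acts on $C(K\backslash\mT)$, and
\begin{equation}\label{eq:extends}
p\inv[1,a]=[1,p(a)]\qquad(a\in\dom p).
\end{equation}
On a solution $B$ we let $p\in F$ act as $\hat p\inv$. Then $[g,a]\mapsto ga$ is an equivariant homomorphism $C(\mT)\to B$.

\begin{Thm}\label{thm:HL}
Let $Q$ be a regular query. Then $(A,P)$ has a finite $Q$-free solution if and only if it has a periodic $Q$-free solution. Given $A$, $P$ and a definable query $Q$, it is decidable whether such a solution exists.
\end{Thm}

\begin{proof}
Finite solutions are periodic, and a periodic $Q$-free solution gives condition (2) of Lemma~\ref{lem:main} for $\mX(A,P)$. Now suppose that condition (1) holds for a cover $\mY$. By Herwig's theorem~\cite{Her}, every pair $(A,P)$ has a finite solution $B_0$, which need not be $Q$-free. Choose a normal subgroup $K$ of finite index in $F$ that acts trivially on $B_0$ and for which $K\backslash\mT$ covers $\mY$. Then $C(K\backslash\mT)$ is finite and $Q$-free. It has a homomorphism to $B_0$ sending $[1,a]$ to $a$, so $a\mapsto[1,a]$ is an embedding. By~\eqref{eq:extends} it is a solution. Both conditions in the theorem are therefore equivalent to (3), which is a finite check by Proposition~\ref{prop:effective}.
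\end{proof}

For a finite family of obstructions, the theorem of Herwig and Lascar shows that periodicity may be dropped. Directed cycles show that in general it may not.

A class of finite structures has the \emph{extension property for partial automorphisms} (EPPA) if every pair $(A,P)$ with $A$ in the class has a solution in the class. A countable $\omega$-categorical structure has the \emph{strict order property} if the instances of some formula $\varphi(\bar z,\bar a)$ define an infinite chain of sets under strict inclusion. A \emph{universal Horn sentence} has the form $\forall\bar x(\alpha_1\wedge\dots\wedge\alpha_n\to\alpha_0)$, where the $\alpha_i$ are relational atoms or equalities and $\alpha_0$ may also be $\bot$. Examples to keep in mind are partial orders, $K_n$-free graphs and equivalence relations on tuples.

\begin{Thm}\label{thm:horn}
Let the finite models of a finite set $\Sigma$ of universal Horn sentences form a Fra\"iss\'e class $\mathcal K$, with limit $M$. Then $\mathcal K$ has EPPA if and only if $M$ does not have the strict order property.
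\end{Thm}

\begin{proof}
The structure $M$ is $\omega$-categorical and eliminates quantifiers. Suppose that it has the strict order property. Then $\varphi(M,\bar a)\subsetneq\varphi(M,\bar b)$ for a quantifier-free $\varphi$ and tuples $\bar a,\bar b$ in the same orbit. Let $A$ consist of $\bar a$, $\bar b$ and a tuple in the difference. For every $B\in\mathcal K$ containing $A$ we have $|\varphi(B,\bar a)|<|\varphi(B,\bar b)|$, as $B$ embeds in $M$ over $A$. So $\bar a\mapsto\bar b$ extends to no automorphism of $B$. This direction is well known.

For the converse, expand $M$ to $M'$ by symbols for inequality and for the complement of each relation. Let $Q$ consist of the finite structures without a homomorphism to $M'$. For a finite $C$ in the larger signature, obtain $\overline C$ from its reduct by adding facts and identifying elements as required by the sentences of $\Sigma$ with $\alpha_0\ne\bot$. Homomorphisms from the reduct to models of $\Sigma$ factor through $\overline C$. Hence $C\notin Q$ if and only if $\overline C\in\mathcal K$ and $\overline C$ respects the inequalities and complement facts of $C$. The failure of this condition is expressible in Datalog, with a binary predicate for the identifications. So $Q$ satisfies Definition~\ref{def:regular}(1) for some $k$ (see Section~\ref{subsec:types}).

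A pp-formula forces $Q$ exactly if it is unsatisfiable in $M'$. Every orbit of tuples is defined in $M'$ by a conjunction of atoms. Taking these conjunctions for $\gamma$, we see that $\alpha\vdash\beta$ means that $\alpha\to\beta$ holds in $M'$. In particular, $Q$ is regular.

Let $A\subseteq M'$ be finite and let $P$ be a set of partial automorphisms of $A$. Let $\tau$ define the orbit of $A$. By homogeneity, $\tau$ is a typing of $\mX(A,P)$, and each $\rho_e$ extends to an automorphism $g_e$ of $M'$. A state $d$ is determined by the set $S(d)\subseteq M^Z$ which it defines when the variables in $A$ stand for themselves. By~\eqref{eq:backforth},
\[
g_eS(d)\subseteq g_eS(\tau\wedge d|_e)=g_eS(d\cdot e\cdot e\inv)=S(d\cdot e).
\]
If $d\cdot e_1\cdots e_m\approx d$, these inclusions compose to $gS(d)\subseteq S(d)$ for $g=g_{e_m}\cdots g_{e_1}$. A strict inclusion would give the infinite chain $g^iS(d)$. Without the strict order property all the inclusions are thus equalities, and $(d,e_1)$ is reversible.

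Lemma~\ref{lem:main} now gives a normal subgroup $K$ of finite index with $C=C(K\backslash\mT)\notin Q$. Then $\overline C\in\mathcal K$, and the action of $F$ passes to $\overline C$. The map $A\to\overline C$ is an embedding, since inequalities and complement facts are respected. By~\eqref{eq:extends}, $\overline C$ is a solution.
\end{proof}

\section{Tools}\label{sec:tools}

\subsection{Computing types}\label{subsec:types}
A pp-formula $\alpha$ with free variables in a non-empty set $V$ has a \emph{canonical structure} $K_\alpha$. Its elements are the members of $V$ and the bound variables of a prenex form, identified according to the equalities; its facts are the relational atoms. The elements named by $V$ are \emph{distinguished}. The formula $\alpha$ forces $Q$ if and only if $K_\alpha\in Q$. If $\gamma$ also has its free variables in $V$, then $K_{\alpha\wedge\gamma}$ is obtained by gluing $K_\alpha$ and $K_\gamma$ along the distinguished elements.

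We use three standard facts.
\begin{enumerate}
\item[(a)] A Datalog query is a possibly infinite disjunction of $k$-variable pp-sentences, for a $k$ computable from the program~\cite{KV}. The canonical structures of such sentences have treewidth less than $k$.
\item[(b)] For a $\GSO$ sentence and a set $V$ one can compute a quantifier rank $r$ such that the truth of the sentence in a structure glued along $V$ depends only on the rank $r$ $\GSO$ theories of the two parts, with constants for $V$.
\item[(c)] Given $w$, it is decidable whether a $\GSO$ sentence has a finite model of treewidth at most $w$.
\end{enumerate}
Facts (b) and (c) are the composition and satisfiability theorems for monadic second-order logic over incidence structures; see~\cite{CE}.

\begin{proof}[Proof of Proposition~\ref{prop:effective}]
Fact (a) provides the width $k$. It suffices to treat non-empty sets $V$. Call $\alpha$ \emph{thin} if the Gaifman graph of $K_\alpha$ has treewidth less than $k$ after removal of the distinguished elements. Conjunctions of thin formulas are thin. We claim:
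\begin{equation}\label{eq:thin}
\begin{gathered}
\text{if $\alpha\wedge\gamma$ forces $Q$, then there is a thin $\alpha'$}\\
\text{such that $\alpha\models\alpha'$ and $\alpha'\wedge\gamma$ forces $Q$.}
\end{gathered}
\end{equation}
Take $W\in Q$ of treewidth less than $k$ and a homomorphism $h\colon W\to K_{\alpha\wedge\gamma}$. Let $\alpha'$ impose the same equalities on $V$ as $\alpha$. Its bound variables are the elements of $W$ that $h$ sends to undistinguished elements of $K_\alpha$. For each fact of $W$ whose image comes from a fact of $K_\alpha$, choose such a fact of $K_\alpha$ and put a corresponding atom into $\alpha'$. In this atom, the positions of distinguished elements are filled with their names in $V$, and the other positions with the entries of the fact of $W$. Then $\alpha'$ is thin, and $h$ witnesses $\alpha\models\alpha'$. The map that fixes the bound variables of $\alpha'$ and agrees with $h$ elsewhere is a homomorphism $W\to K_{\alpha'\wedge\gamma}$. This proves~\eqref{eq:thin}.

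By (c) we can compute formulas $\gamma_1,\dots,\gamma_m$ whose canonical structures realise all rank $r$ theories that occur in treewidth less than $k+|V|$. By (b), each thin formula is $\approx$-equivalent to some $\gamma_i$.

Let $\alpha$ and $\beta$ have their free variables in $V$. If some $\gamma$ refutes $\alpha\vdash\beta$, we may quantify its variables outside $V$. By~\eqref{eq:thin}, with the roles of the conjuncts exchanged, we may then weaken it to a thin formula that still refutes $\alpha\vdash\beta$. So it suffices to test $\gamma_1,\dots,\gamma_m$. Hence $\vdash$ is decidable, and there are finitely many types over $V$.

Finally, given $\alpha$, apply~\eqref{eq:thin} to each $\gamma_i$ for which $\alpha\wedge\gamma_i$ forces $Q$. The conjunction of the resulting formulas is thin and $\approx$-equivalent to $\alpha$. Thus the $\gamma_i$ represent all types.
\end{proof}

\subsection{Partial bijections along paths}
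Suppose that a graph covers a graph $\mW$. The \emph{content} $\co(p)$ of a path $p$ in it is the set of edges of $\mW$ traversed by the image of $p$, together with their inverses. A path $q$, in the same or another cover of $\mW$, is a \emph{substitute} for $p$ if $\co(q)\subseteq\co(p)$ and the images of $p$ and $q$ in $\mW$ have the same initial vertex and the same terminal vertex.

\begin{Lemma}\label{lem:monodromy}
Let $\mX$ be a finite connected graph with finite sets $S_v$ at the vertices and partial bijections $\lambda_e$ from $S_u$ to $S_v$ on the edges $e\colon u\to v$, where $\lambda_{e\inv}=\lambda_e\inv$. Write $\lambda_p$ for the composite along a path $p$. There is a finite cover $\mW$ of $\mX$, without loop edges, such that $\lambda_q$ extends $\lambda_p$ whenever $q$ is a substitute for $p$.
\end{Lemma}

\begin{proof}
Embed all $S_v$ in one finite set $S$. Extend the $\lambda_e$ to permutations $\hat\lambda_e$ of $S$, with $\hat\lambda_{e\inv}=\hat\lambda_e\inv$. Consider the graph with vertices $(v,g,i)$, for $g\in\operatorname{Sym}(S)$ and $i\in\mathbb Z/2\mathbb Z$, in which $e\colon u\to v$ lifts to edges $(u,g,i)\to(v,\hat\lambda_eg,i+1)$. It has no loops. Let $\mW$ be one of its components.

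Let the image of $p$ start at $(u,g,i)$, and let $s\in\dom\lambda_p$. Label each vertex $(v,g',i')$ with $g'g\inv(s)$. For every edge $e$ on the image of $p$, the partial map $\lambda_e$ sends the label of the initial vertex of $e$ to that of its terminal vertex. The same then holds for $e\inv$, and so for every edge on the image of $q$. Hence $\lambda_q(s)$ is defined and equals the label of the terminal vertex, which is $\lambda_p(s)$.
\end{proof}

\subsection{$N$-acyclic covers}
Let $\mY$ cover $\mW$, and let $I$ be a set of edges of $\mW$ closed under inversion. The \emph{$I$-component} $y[I]$ of a vertex $y$ of $\mY$ is the set of vertices reached from $y$ by paths with content in $I$. A \emph{coset cycle} of length $m\ge2$ is a family $(y_i,I_i)_{i\in\mathbb Z/m\mathbb Z}$ such that, for all $i$,
\[
y_{i+1}\in y_i[I_i]\qquad\text{and}\qquad y_i[I_{i-1}\cap I_i]\cap y_{i+1}[I_i\cap I_{i+1}]=\varnothing .
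\]
The cover is \emph{$N$-acyclic} if it has no coset cycle of length at most $N$.

\begin{Thm}[Otto~\cite{O2}]\label{thm:otto}
For every $N\ge2$, every finite connected graph has a finite $N$-acyclic cover.
\end{Thm}

In~\cite{O2} this is stated as the existence of finite $N$-acyclic groupoids over a given finite graph. The cover is a component of the Cayley graph of such a groupoid. Being $2$-acyclic means that
\begin{equation}\label{eq:2acyclic}
y[I]\cap y[J]=y[I\cap J]
\end{equation}
for all $y,I,J$. This case also follows from the main lemma of~\cite{ABO1}.

\section{Two lemmas on paths}\label{sec:two}

The first lemma moves a bounded number of paths from a finite cover into the tree. It is a variant of the strengthened form of Ash's theorem in~\cite{ABO2}, and we include its derivation from acyclicity. The second shows that a bounded number of paths is all we need.

\subsection{Lifting paths}
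Let $\mT$ be the universal cover of $\mW$. Let $p$ be a path from $y$ to $y'$ in some cover of $\mW$. A map $f$ with values in $\mT$ \emph{respects} $p$ if it is defined at $y$ and $y'$ and the geodesic from $f(y)$ to $f(y')$ is a substitute for $p$.

\begin{Lemma}[lifting]\label{lem:lifting}
Let $N\ge3$, let $\mY$ be an $N$-acyclic cover of $\mW$, and let $\pi\colon\mT\to\mY$ be a morphism of covers. For any paths $p_1,\dots,p_m$ in $\mY$ with $m\le N$, there is a map $f$ from the set of their endpoints to $\mT$ which respects every $p_i$ and satisfies $\pi f(y)=y$.
\end{Lemma}

\begin{proof}
Let $3\le l\le N$, and let $K_i$, for $i\in\mathbb Z/l\mathbb Z$, be $I_i$-components such that consecutive ones meet. Choose $y_i\in K_{i-1}\cap K_i$. As $(y_i,I_i)$ is not a coset cycle,
\begin{equation}\label{eq:three}
K_{i-1}\cap K_i\cap K_{i+1}\ne\varnothing\quad\text{for some }i.
\end{equation}
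In particular, three components that meet pairwise have a common vertex. The same follows for any finite number of components by induction: replace two of them by their intersection, which is a component by~\eqref{eq:2acyclic} and meets each of the others.

Now put $I_i=\co(p_i)$, and let $K_i$ be the $I_i$-component containing $p_i$. By~\eqref{eq:three}, the intersection graph of $K_1,\dots,K_m$ has no induced cycle of length four or more. It therefore has a clique tree~\cite{Gav}. This is a finite tree $\mS$ whose nodes $s$ carry the maximal cliques $J_s\subseteq\{1,\dots,m\}$, in such a way that $\{s\colon i\in J_s\}$ is connected for every $i$. Choose a vertex $y_s\in\bigcap_{i\in J_s}K_i$ for each $s$.

For each endpoint $y$, the set $\{i\colon y\in K_i\}$ is a clique. Attach a new leaf $s(y)$ carrying this set to a node whose clique contains it, and put $y_{s(y)}=y$. The connectedness condition still holds.

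Let $s$ and $s'$ be adjacent nodes. By~\eqref{eq:2acyclic}, there is a path from $y_s$ to $y_{s'}$ whose content lies in $I_i$ for every $i\in J_s\cap J_{s'}$. If there is no such $i$, take any path. Since $\mS$ is a tree, these paths lift coherently to $\mT$: there are vertices $t_s$ with $\pi(t_s)=y_s$ such that the chosen path from $y_s$ to $y_{s'}$ lifts to a path from $t_s$ to $t_{s'}$. Put $f(y)=t_{s(y)}$.

If $p_i$ runs from $y$ to $y'$, then $i\in J_s$ for all $s$ between $s(y)$ and $s(y')$. So $f(y)$ and $f(y')$ are joined by a path with content in $I_i$. The geodesic between them uses only edges of that path.
\end{proof}

\subsection{Bounded witnesses}\label{subsec:bounded}
Fix a regular query $Q$ of width $k$ and a pattern $\mX$ with a reversible typing. Let $n$ be the number of pairs $(v,d)$ with $d$ a state at $v$.

If $(d,e)$ is reversible, then so is $(d\cdot e,e\inv)$, and it leads back to $d$. The reversible steps along $e$ thus form a partial bijection $\theta_e$ between sets of states, with $\theta_{e\inv}=\theta_e\inv$. Apply Lemma~\ref{lem:monodromy} to the disjoint unions of $\rho_e$ and $\theta_e$. We obtain a finite cover $\mW$ of $\mX$, whose universal cover is again $\mT$. From now on, contents are taken in $\mW$. If a geodesic $q$ in $\mT$ is a substitute for a path $p$, then:
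\begin{enumerate}
\item[(S1)] $\rho_q$ extends $\rho_p$;
\item[(S2)] $d\cdot q\approx d\cdot p$ if $d$ makes only reversible steps along $p$;
\item[(S3)] $d\cdot q\approx d\cdot p$ if $p$ is a single edge.
\end{enumerate}
The first two come from the lemma. For (S3), the image of $q$ in $\mW$ is a reduced path that uses only one non-loop edge and its inverse and has the endpoints of that edge. So it is that edge.

We use the elements of $C(\mT)$ as variables. For a vertex $t$ of $\mT$ and a formula $d$ over $A_t\cup Z$, let $d^t$ result from replacing each $a\in A_t$ by $[t,a]$. Put
\[
\Gamma:=\{\tau_t^t\colon t\text{ a vertex of }\mT\}.
\]
For a map $c$ from $Z$ to $C(\mT)$, let $\beta(c)$ result from replacing each free $z$ in $\beta$ by $c(z)$. For every edge $e\colon t\to t'$ of $\mT$ we have
\begin{equation}\label{eq:sound}
d^t\wedge\tau_{t'}^{t'}\models(d\cdot e)^{t'} .
\end{equation}

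What $\Gamma$ says about a tuple can be computed by carrying states. Let $Z'\subseteq Z$, and let $c(z)=[t_z,a_z]$ for $z\in Z'$. Choose a root $t_0$, and let $\mU$ be the smallest subtree of $\mT$ containing $t_0$ and all $t_z$. Starting from the leaves of $\mU$, define states
\begin{equation}\label{eq:recursion}
d_t:=\tau_t\wedge\bigwedge_{z\colon t_z=t}(z=a_z)\wedge\bigwedge_{t'\text{ child of }t}d_{t'}\cdot e_{t'},
\end{equation}
where $e_{t'}$ is the edge from $t'$ to its parent.

\begin{Prop}\label{prop:evaluation}
If $\beta$ is a pp-formula with free variables in $Z'$ and $\Gamma\vdash\beta(c)$, then $d_{t_0}\vdash\beta$.
\end{Prop}

\begin{proof}
Attaching to $\mU$ a new leaf $t'$ with parent $t$ adds the conjunct $\tau_{t'}\cdot e_{t'}$ to $d_t$. By (T2) this conjunct is $\approx$-equivalent to $\tau_t$, so no type changes. We may therefore enlarge $\mU$ until $\bigwedge_{t\in\mU}\tau_t^t\vdash\beta(c)$. Then
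\[
\delta:=\bigwedge_{t\in\mU}\tau_t^t\wedge\bigwedge_{z\in Z'}\big(z=c(z)\big)\ \vdash\ \beta .
\]
Let $\delta_t$ be the part of $\delta$ contributed by $t$ and its descendants, the equality for $z$ being contributed by $t_z$. Let $t'$ be a child of $t$. An element that lies in a piece of the branch at $t'$, but not in the piece at $t$, lies in no piece outside that branch. Its quantifier can thus be moved onto $\delta_{t'}$. By induction, $d_t^t$ is logically equivalent to $\delta_t$ with all elements outside the piece at $t$ existentially quantified. No element of $C(\mT)$ is free in $\beta$, so $d_{t_0}^{t_0}\vdash\beta$. Renaming $[t_0,a]$ to $a$ gives the claim.
\end{proof}

\begin{Lemma}[bounded witnesses]\label{lem:bounded}
Let $c(z)=[t_z,a_z]$ for $z\in Z$, and let $\beta$ be a pp-formula with free variables in $Z$ such that $\Gamma\vdash\beta(c)$. There is a set of at most
\[
L:=2k(2n+1)
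\]
paths in $\mT$, with all $t_z$ among their endpoints, that has the following property. If $f$ respects these paths and $c'(z)=[f(t_z),a_z]$, then $\Gamma\vdash\beta(c')$.
\end{Lemma}

\begin{proof}
Take one of the $t_z$ as the root $t_0$, and form $\mU$ and the states $d_t$ as above. Call a vertex of $\mU$ \emph{special} if it is some $t_z$ or has at least two children. There are fewer than $2k$ special vertices. Each special $t'\ne t_0$ is joined to its nearest special proper ancestor by a geodesic $p_{t'}$. For special $t$, equation~\eqref{eq:recursion} gives
\begin{equation}\label{eq:special}
d_t\approx\tau_t\wedge\bigwedge_{z\colon t_z=t}(z=a_z)\wedge\bigwedge_{t'\colon p_{t'}\text{ ends in }t}d_{t'}\cdot p_{t'} .
\end{equation}

Carry $d_{t'}$ along $p_{t'}$. The typing is reversible, so a pair $(v,d)$ from which an irreversible step is taken cannot occur again later. There are thus at most $n$ irreversible steps. Cut $p_{t'}$ into at most $2n+1$ subpaths, each of which is a single edge or involves only reversible steps. Our set consists of all these subpaths and the empty path at $t_0$. It has at most $L$ members.

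Let $f$ respect these paths. Say that a state $d$ \emph{holds at} a vertex $t$ of $\mT$ if $\Gamma\vdash d^t(c')$. By~\eqref{eq:sound}, if $d$ holds at the initial vertex of a path $q$, then $d\cdot q$ holds at its terminal vertex. We show, starting from the leaves, that $d_t$ holds at $f(t)$ for every special $t$.

The first conjunct of~\eqref{eq:special} holds at $f(t)$ by the definition of $\Gamma$, and the equalities hold by the definition of $c'$. Let $p_{t'}$ end in $t$. Replace each of its subpaths by the geodesic between the $f$-images of its endpoints. This yields a path $q$ from $f(t')$ to $f(t)$. Successive applications of (S2) and (S3) give $d_{t'}\cdot q\approx d_{t'}\cdot p_{t'}$. By induction $d_{t'}$ holds at $f(t')$, so $d_{t'}\cdot p_{t'}$ holds at $f(t)$.

Hence $d_{t_0}$ holds at $f(t_0)$. By Proposition~\ref{prop:evaluation} we have $d_{t_0}\vdash\beta$, and so $\Gamma\vdash\beta(c')$.
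\end{proof}

\section{Construction of the finite amalgam}\label{sec:construction}

We now prove Lemma~\ref{lem:main}. For (1)$\Rightarrow$(2), choose a normal subgroup $K$ of finite index in $F$ such that $K\backslash\mT$ covers $\mY$, and take $B=C(K\backslash\mT)$.

\subsection{From periodic actions to reversible typings}
We prove (2)$\Rightarrow$(3). Let $h\colon C(\mT)\to B$ be as in (2). We regard the elements of $B$ as new variables, and let $\Delta$ be the set of facts of $B$. For a formula $d$ over $A_t\cup Z$, let $d\langle t\rangle$ result from replacing each $a\in A_t$ by $h[t,a]$.

Let $t$ lie over $v$. The types $\delta$ over $A_v$ with $\Delta\vdash\delta\langle t\rangle$ are finite in number and closed under conjunction. Let $\tau_v$ be the strongest of them. It does not depend on $t$, since $F$ is transitive on the vertices over $v$, preserves $\Delta$, and commutes with $h$.

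Condition (T1) holds because $h$ is a homomorphism. For an edge $e\colon t\to t'$ of $\mT$, the formulas $(d|_e)\langle t\rangle$ and $(e_*d)\langle t'\rangle$ are logically equivalent, and both follow from $d\langle t\rangle$. This gives (T2), and also
\begin{equation}\label{eq:inB}
\Delta\cup\{d\langle t\rangle\}\vdash(d\cdot e)\langle t'\rangle,\qquad
\Delta\cup\{(d|_e)\langle t\rangle\}\vdash(d\cdot e)\langle t'\rangle .
\end{equation}
If $\tau_v$ forced $Q$, then so would $\tau_v\langle t\rangle$, and hence some finite conjunction of facts of $B$. As $B$ is $Q$-free, (T3) holds.

Let $p$ be a closed path at $v$ with first edge $e$, and let $d\cdot p\approx d$. The lift of $p$ at $t$ ends in $gt$ for some $g\in F$. Choose $j\ge1$ such that $g^j$ fixes all the elements $h[t,a]$. The lift of $p^j$ at $t$ ends in $g^jt$, and $d\langle g^jt\rangle=d\langle t\rangle$. Apply the second part of~\eqref{eq:inB} to the first edge of this lift, and the first part to all further edges. We obtain a finite conjunction $\Delta_0$ of facts of $B$ with
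\[
\Delta_0\wedge(d|_e)\langle t\rangle\vdash d\langle t\rangle .
\]
Let $\eta$ be the conjunction of the equalities $a=h[t,a]$ for $a\in A_v$. Then $\Delta_0\wedge\eta\wedge d|_e\vdash d$. Let $\delta$ be $\Delta_0\wedge\eta$ with all elements of $B$ existentially quantified. None of these is free in $d$, so $\delta\wedge d|_e\vdash d$. Moreover $\Delta_0\models\delta\langle t\rangle$, whence $\tau_v\vdash\delta$. Therefore $\tau_v\wedge d|_e\vdash d$, and the typing is reversible.

\subsection{Definition of the cover}
We prove (3)$\Rightarrow$(1). Given a reversible typing, let $\mW$, $\Gamma$ and $L$ be as in Section~\ref{subsec:bounded}. By Theorem~\ref{thm:otto}, choose a finite $N$-acyclic cover $\mY$ of $\mW$ for
\[
N:=2L+k .
\]
Let $\pi\colon\mT\to\mY$ be a morphism of covers of $\mW$. We write $\pi$ also for the induced surjection $C(\mT)\to C(\mY)$. A \emph{lift} of a map $b\colon Z\to C(\mY)$ is a map $c\colon Z\to C(\mT)$ with $\pi c=b$. Different lifts may have quite different properties. The choice of $\mY$ allows them to be merged.

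\begin{Prop}\label{prop:merge}
Let $c_1,c_2$ be lifts of $b$, and let $\beta_1,\beta_2$ be pp-formulas with free variables in $Z$ such that $\Gamma\vdash\beta_1(c_1)$ and $\Gamma\vdash\beta_2(c_2)$. Then $\Gamma\vdash(\beta_1\wedge\beta_2)(c)$ for some lift $c$ of $b$.
\end{Prop}

\begin{proof}
Write $c_i(z)=[t_z^i,a_z^i]$. Lemma~\ref{lem:bounded} provides at most $L$ paths in $\mT$ for each $i$; project them to $\mY$. For each $z$ we have $[\pi t_z^1,a_z^1]=[\pi t_z^2,a_z^2]$ in $C(\mY)$. So there is a path $p_z$ in $\mY$ from $\pi t_z^1$ to $\pi t_z^2$ with $\rho_{p_z}(a_z^1)=a_z^2$. Together with the projected paths, these make at most $N$ paths. Let $f$ be given for them by Lemma~\ref{lem:lifting}.

The map $f\pi$ respects the original paths in $\mT$. Hence $\Gamma\vdash\beta_i(c_i')$ for $c_i'(z)=[f\pi t_z^i,a_z^i]$. The geodesic from $f\pi t_z^1$ to $f\pi t_z^2$ is a substitute for $p_z$, so it carries $a_z^1$ to $a_z^2$ by (S1). Thus $c_1'=c_2'$. This map is a lift of $b$, because $\pi f$ is the identity.
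\end{proof}

\subsection{Properties of $C(\mY)$}

\begin{Prop}\label{prop:transfer}
Let $\beta$ be a pp-formula all of whose variables, free or bound, lie in $Z$. If $\beta$ is true in $C(\mY)$ under $b\colon Z\to C(\mY)$, then $\Gamma\vdash\beta(c)$ for some lift $c$ of $b$.
\end{Prop}

\begin{proof}
We argue by induction on $\beta$. For $\top$ take any lift. For an equality, lift both variables to the same element.

Let $\beta$ be a relational atom. Its value under $b$ is the image of a fact of some $A_y$. The map $a\mapsto[y,a]$ is injective: an empty path is a substitute for any closed path $p$ at $y$, so $\rho_p$ is a partial identity by (S1). Choose $t$ with $\pi t=y$. For the variables $z$ of the atom, lift $b(z)=[y,a]$ to $[t,a]$, and lift the other variables arbitrarily. Then $\Gamma\vdash\beta(c)$ by (T1).

Conjunctions are handled by Proposition~\ref{prop:merge}.

Let $\beta=\exists z\,\beta'$. Then $\beta'$ is true under some $b'$ that agrees with $b$ except possibly at $z$. By induction, $\Gamma\vdash\beta'(c')$ for a lift $c'$ of $b'$, and hence $\Gamma\vdash\beta(c')$. Since $z$ is not free in $\beta$, we may change $c'(z)$ to any preimage of $b(z)$.
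\end{proof}

Suppose now that $C(\mY)\in Q$. As $Q$ has width $k$, the structure $C(\mY)$ satisfies a pp-sentence $\beta$ with variables in $Z$ that forces $Q$. Proposition~\ref{prop:transfer} gives $\Gamma\vdash\beta$. Proposition~\ref{prop:evaluation}, with $Z'=\varnothing$ and any root $t_0$, gives $\tau_{t_0}\vdash\beta$. Then $\tau_{t_0}$ forces $Q$, contrary to (T3). So $C(\mY)$ is $Q$-free, and the proof of Lemma~\ref{lem:main} is complete.\qed

\medskip
The sentence $\beta$ may be arbitrarily long, so Proposition~\ref{prop:merge} is applied arbitrarily often. One cover serves for all these applications for two reasons. Each merge returns a lift of the \textsl{same} tuple of $C(\mY)$, and after each merge Lemma~\ref{lem:bounded} brings the number of witnessing paths back down to $L$.

Two questions are left open. The algorithm computes all types, and we have not determined the complexity of the problems in Corollary~\ref{cor:PDL}. Also, Theorem~\ref{thm:GNR} does not allow parametrised fixed points to be nested with recursion through negation, so it does not cover the whole logic of~\cite{BBV}.

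\end{document}
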